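\documentclass{amsart}
\usepackage{amssymb, amsmath}

\title{Variation of the canonical height over a base of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\kb}{\overline{k}}
\newcommand{\h}{\hat{h}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
Ingram proved, in analogy with a theorem of Tate, that the canonical height of a marked point in a one-parameter family of polynomials satisfies
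\[\h_{f_t}(P_t)=h_D(t)+O(1)\]
for a divisor $D$ on the base. We prove this for all rational functions and any number of parameters, with $D$ now, necessarily, a b-divisor. For polarized dynamical systems of dimension $N$ over a base of dimension $r$, we show that the error is $O(1)$ if $m=\min\{r,N\}$ equals $1$, and is $o(h(t)^{1-1/m})$ otherwise. The exponent $1-1/m$ is best possible for every $r$ and $N$, even when $D$ is an ordinary divisor.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a dynamical system $f$ of degree $d$ and a point $P$ depend algebraically on a parameter $t$, which ranges over a curve $X$ defined over a number field $k$. Call and Silverman \cite[Theorem~4.1]{cs} found the main term of the canonical height $\h_{f_t}(P_t)$ as $h(t)\to\infty$, and asked whether there is a divisor $D$ on $X$ with
\begin{equation}\label{eq:tate}
\h_{f_t}(P_t)=h_D(t)+O(1).
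\end{equation}
For the N\'eron--Tate height on an elliptic surface this is a theorem of Tate \cite{tate}. Ingram \cite[Theorem~1]{ingram} proved \eqref{eq:tate} for polynomials in one variable, with $D=\lim d^{-n}f^n(P)^*(\infty)$, and Favre and Gauthier \cite{fg} showed that the local error terms are then continuous. The estimate was extended to certain rational functions \cite{gm, my} and certain polynomial maps in several variables \cite{ingram2}. DeMarco and Mavraki \cite{dm} proved it for any rational function, provided that $P$ lies in the Fatou set at every place of $k(X)$. For arbitrary polarized systems, Ingram \cite{ingram3} obtained the error term $O(h(t)^{2/3})$, or $O(h(t)^{1/2})$ if $X=\PP^1$.

These results all concern one parameter. With several parameters, it follows from \cite[Theorem~3.1]{cs} that $\h_{f_t}(P_t)$ lies within $\epsilon h(t)+O_\epsilon(1)$ of a Weil height on a blow-up of the base which depends on $\epsilon$. Yuan and Zhang \cite{yz} assemble these approximations into an adelic line bundle. In general no single blow-up will do. This is familiar for elliptic curves \cite{bkk}, and we will see below that it already happens for quadratic polynomials. The divisor in \eqref{eq:tate} must therefore be replaced by a b-divisor. We show that, with this change, \eqref{eq:tate} holds for every rational function over a base of any dimension. It can fail when both base and fibre have dimension at least two, and we determine the optimal exponent in the error term.

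From now on, $X$ is a normal, geometrically integral, projective variety of dimension $r\geq 1$ over $k$, and $K=k(X)$. Let $V$ be a projective variety of dimension $N\geq 1$ over $K$, let $f:V\to V$ be a morphism, and let $L$ be an ample line bundle with $f^*L\cong L^{\otimes d}$, $d\geq 2$. Let $P\in V(K)$. For $t$ in a dense open subset of $X$ these data specialize, and $\h_{f_t}(P_t)$ denotes the canonical height relative to $L_t$.

A \emph{model} of $X$ is a normal projective variety with a birational morphism to $X_{\kb}$. A \emph{b-divisor} $\bE$ assigns a real number $\bE(\nu)$ to each valuation $\nu=\ord_\Gamma$, where $\Gamma$ is a prime divisor on a model, with only finitely many non-zero values on each model. An $\RR$-Cartier divisor on a model defines a b-divisor by pull-back, and such b-divisors are called \emph{Cartier}. To measure heights, we choose a finite $k$-morphism
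\[\pi=[1:x_1:\cdots:x_r]:X\to\PP^r.\]
Let $H$ be the pull-back of the hyperplane at infinity, let $U=X\setminus\Supp(H)$, and let $h(t)$ be the Weil height of $\pi(t)$. One can choose $\pi$ so that $U$ lies in any given dense open set. By $o(h^\theta)$ we mean a quantity bounded in absolute value by $\epsilon h^\theta+O_\epsilon(1)$ for every $\epsilon>0$.

In Section~\ref{sec:heights} we attach a height $h_\bD$ to a b-divisor $\bD$, using its Riemann--Roch spaces. This height depends only on $\bD$ and $\pi$, and it increases with $\bD$. If $\bD$ is an $\RR$-Cartier divisor $D$ on $X$ with $D+H$ ample, it is a Weil height for $D$.

\begin{theorem}\label{th:main}
Let $X$, $V$, $f$, $L$, and $P$ be as above, and let $m=\min\{r,N\}$. There are a b-divisor $\bD=\bD(f,P)$ and a dense open set $U_0\subseteq X$ such that, for any $\pi$ with $U\subseteq U_0$, we have
\begin{equation}\label{eq:main}
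\h_{f_t}(P_t)=h_\bD(t)+\begin{cases}O(1)&\text{if }m=1,\\ o\left(h(t)^{1-1/m}\right)&\text{if }m\geq 2,\end{cases}
\end{equation}
as $t\in U(\kb)$ varies. In all cases the error is bounded above.
\end{theorem}

The b-divisor is the expected one. Its coefficient $\bD(\nu)$ is the local canonical height of $P$ at $\nu$, so that $\bD$ represents the geometric part of the adelic line bundle of \cite{yz}. For a polynomial over a curve it is Ingram's divisor. The theorem has the following consequence for ordinary Weil heights.

\begin{corollary}\label{cor:main}
Let $\Ecal(t)$ denote an error term of the size appearing in \eqref{eq:main}, and let $E$ denote an $\RR$-Cartier divisor on a model of $X$. Each estimate below is understood to hold on some dense open set.
\begin{enumerate}
\item[(a)] If $\bD\leq E$, then $\h_{f_t}(P_t)\leq h_E(t)+O(1)$. If $\bD\geq E$, then $\h_{f_t}(P_t)\geq h_E(t)+\Ecal(t)$.
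\item[(b)] There is an $E$ with $\h_{f_t}(P_t)=h_E(t)+o(h(t))$ if and only if $\bD$ is Cartier. In that case $\h_{f_t}(P_t)=h_E(t)+\Ecal(t)$ for $E=\bD$.
\end{enumerate}
\end{corollary}

Thus, for a family of rational functions, if the canonical height is within $o(h)$ of some Weil height, then it is within $O(1)$ of one. On a curve every b-divisor is Cartier, and the case $r=1$ gives \eqref{eq:tate} for all polarized systems, with an $\RR$-divisor of degree $\h_f(P)$.

Our second theorem shows that the unbounded error for $m\geq 2$ really occurs, and that it is not caused by the use of b-divisors.

\begin{theorem}\label{th:sharp}
Suppose that $m=\min\{r,N\}\geq 2$, let $d\geq 3$, and set
\[\theta=1-\frac{\log d}{(m-1)\log d+\log(d-1)}.\]
Let $X=\PP^m\times\PP^{r-m}$. There are an endomorphism $f$ of $\PP^N$ of degree $d$ and a point $P$, both defined over $\QQ(X)$, such that $\bD(f,P)$ is a Cartier divisor $D$ on $X$ and, for some $c>0$,
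\[\h_{f_t}(P_t)\leq h_D(t)-c\,h(t)^{\theta}\]
on a Zariski dense set of $t\in X(\QQ)$. Since $\theta\to 1-1/m$ as $d\to\infty$, the exponent in Theorem~\ref{th:main} cannot be lowered for any $r$ and $N$.
\end{theorem}

For example, over $\PP^2$ take $P_t=[1:2+t_2^2:t_1^2]$ and
\[f_t[z_0:z_1:z_2]=\left[z_0^2(z_1-t_1z_0):z_1^2(z_1-t_1z_0)+t_2z_0^3:z_2^3\right].\]
Each $t\mapsto f_t^n(P_t)$ is a morphism $\PP^2\to\PP^2$ of degree $2\cdot 3^n$, so one would expect $\h_{f_t}(P_t)=2h(t)+O(1)$ for the usual height $h$. But at $t=(2^{2^n},2^{6^n})$ we have
\[\h_{f_t}(P_t)\leq 2h(t)-\tfrac{1}{3}2^n\log 2+2\log 3.\]

\begin{remark}
Ordinary divisors do not suffice for $f(z)=z^2-t_1^2$ and $P=t_2$. Let $\alpha=t_1+\cdots$ be a fixed point of $f$ in $\QQ((t_1^{-1}))$. For $j\geq 0$, let $Q$ be the sum of its terms of degree greater than $-j$, and write $t_2=Q+yt_1^{-j}$. Let $\nu$ be the valuation $-\deg_{t_1}$ on $\kb(y)(t_1)$. From $f(z)-\alpha=(z-\alpha)(z+\alpha)$ we find that $f^{j+1}(P)$ has degree $1$, with transcendental leading coefficient. Hence $\bD(\nu)=2^{-j-1}$. The coefficients of a Cartier b-divisor lie in a finitely generated group, so $\bD$ is not Cartier.
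\end{remark}

\begin{remark}
The divisors in \cite{ingram} and \cite{dm} have rational coefficients. We do not prove this for general rational functions (compare \cite[Conjecture~1.2]{dm} and the discussion there). Nor do we determine the best exponent for a fixed degree $d$.
\end{remark}

To prove Theorem~\ref{th:main}, we compare $h_\bD$ with the height of $f^n(P)$ at each place, and track the increase in the discrepancy from $n-1$ to $n$. Any increase forces Monge--Amp\`ere mass of order at least $d^{-mn}$ to lie close to $H$. A single arithmetic intersection number bounds the mass near $H$ for all places and all $n$ together. This last step is the only use of arithmetic, and some such step is needed: over $\CC$ the local error can be unbounded even when $r=N=1$ \cite{do}. The use of the comparison principle on level sets is modelled on Ko\l odziej's method \cite{kol}. Local errors which are summable, rather than almost all zero, appear in \cite{my, dm}, and the final choice of $n$ in terms of $h(t)$ is as in \cite{ingram3}. The families in Theorem~\ref{th:sharp} adapt the Masser--Philippon example for the Nullstellensatz (see \cite{brownawell}).

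\section{Local and global heights}\label{sec:heights}

For each place $v\in M_k$, let $n_v=[k_v:\QQ_v]/[k:\QQ]$, and embed $\kb$ in the completed algebraic closure $\CC_v$ of $k_v$. The norm $\|\cdot\|_v$ of a vector is Euclidean if $v$ is archimedean, and is the maximum norm otherwise. An \emph{$M_k$-constant} is a family of real numbers $c_v$, almost all zero, and $O_v(1)$ denotes a quantity bounded in absolute value by an $M_k$-constant. The \emph{height associated to} a family of functions $g_v$ on $U(\CC_v)$ is
\[t\longmapsto\sum_{v\in M_k}\frac{n_v}{[k(t):k]}\sum_{t'}g_v(t'),\]
where $t'$ runs over the Galois conjugates of $t\in U(\kb)$. For instance, $h$ is associated to
\[\lambda_v=\log\max\{1,|x_1|_v,\dots,|x_r|_v\}.\]
Every $s\in \kb[U]$ is integral over $\kb[x_1,\dots,x_r]$, and so for some integer $a$ we have
\begin{equation}\label{eq:growth}
\log|s|_v\leq a\lambda_v+O_v(1)\quad\text{for all }v,\qquad -\nu(s)\leq aH(\nu)\quad\text{for all }\nu.
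\end{equation}
We write $|s|_{v,\sup}$ for the supremum of $|s|_v$ on $\{t\in U(\CC_v):\lambda_v(t)=0\}$.

Let $\bE$ be a b-divisor bounded above by a multiple of $H$. Its Riemann--Roch space
\[\Lcal(\bE)=\{s\in\kb(X):\nu(s)+\bE(\nu)\geq 0\text{ for all }\nu\}\]
is contained in $\kb[U]$, and we set
\[\Lambda_{\bE,v}(t)=\sup\left\{\tfrac1j\log|s(t)|_v:j\geq 1,\ s\in\Lcal(j\bE),\ |s|_{v,\sup}\leq 1\right\}.\]
This is a form of Siciak's extremal function \cite{siciak}; at archimedean places it is close to the envelopes studied by Darvas and Xia \cite{dx}. It increases with $\bE$, and multiplying functions shows that $\Lambda_{\bE,v}+\Lambda_{\bE',v}\leq\Lambda_{\bE+\bE',v}$. Since $|\kb^*|_v$ is dense in $\RR^+$, we have $\Lambda_{\bE,v}\geq\frac1j\log(|s|_v/|s|_{v,\sup})$ for every non-zero $s\in\Lcal(j\bE)$. We define
\[\lambda_{\bD,v}=\Lambda_{\bD+H,v}-\lambda_v,\]
and let $h_\bD$ be the associated height. For $\bD=\bD(f,P)$, the sum defining $h_\bD(t)$ is finite by Lemma~\ref{lem:weil}(a) and \eqref{eq:easy} below.

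\begin{lemma}\label{lem:weil}
\textup{(a)} For each integer $a\geq 1$ we have $\Lambda_{aH,v}\leq a\lambda_v$.

\textup{(b)} Let $E$ be an ample $\RR$-Cartier divisor on $X$, supported in $\Supp(H)$, with Weil functions $g_{E,v}$. Then $\Lambda_{E,v}=g_{E,v}+O_v(1)$.
\end{lemma}

\begin{proof}
(a) Let $s\in\Lcal(bH)$ with $|s|_{v,\sup}\leq1$. The $i$th coefficient of the characteristic polynomial of $s$ over $\kb(x_1,\dots,x_r)$ is a polynomial of degree at most $ib$. It is bounded by $2^{\deg\pi}$ on the unit polydisk, and hence by $2^{\deg\pi}\exp(ib\lambda_v)$ everywhere. So $\log|s|_v\leq b\lambda_v+B$, where $B$ depends only on $\deg\pi$. Applying this to the powers of $s$ removes $B$.

(b) The $\RR$-Cartier divisors supported in $\Supp(H)$ form a finite-dimensional space spanned by Cartier divisors, in which the ample cone is open. We may therefore write $E=a_0H+\sum_{i\geq1} a_iE_i$, with all $a_i>0$ and each $E_i$ very ample and supported in $\Supp(H)$. Let $B_0=\{1,x_1,\dots,x_r\}$, and let $B_i$ be a basis of $\Lcal(E_i)$. Then
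\[g_{E,v}=\sum_{i\geq 0}a_i\log\max_{s\in B_i}|s|_v+O_v(1).\]
Choose an integer $b$ with $bH+\sum\tau_iE_i\geq 0$ for all $\tau_i\in[0,1]$. For large $j$ and any $s_i\in B_i$,
\[s_0^{\lfloor ja_0\rfloor-b}\prod_{i\geq1}s_i^{\lfloor ja_i\rfloor}\in\Lcal(jE).\]
Letting $j\to\infty$, and bounding $|s_i|_{v,\sup}$ by \eqref{eq:growth}, gives $\Lambda_{E,v}\geq g_{E,v}+O_v(1)$. For the reverse inequality, take an integer $a$ with $E'=aH-E$ ample. By (a) and the lower bound for $E'$,
\[\Lambda_{E,v}\leq a\lambda_v-\Lambda_{E',v}\leq a\lambda_v-g_{E',v}+O_v(1)=g_{E,v}+O_v(1).\qedhere\]
\end{proof}

We now define $\bD(f,P)$ and $U_0$. For a suitable $q\geq 1$, the bundle $L^{\otimes q}$ embeds $V$ in some $\PP^{N'}$ in such a way that $f$ is given by forms $F=(F_0,\dots,F_{N'})$ of degree $d$ with no common zero on $V$. (If $L$ is $\Ocal(1)$ on $\PP^N$, take $q=1$.) After a linear change of coordinates, $z_0,\dots,z_N$ have no common zero on $V$ either. By the Nullstellensatz, a power of each $z_i$ lies in both $(F_0,\dots,F_{N'})$ and $(z_0,\dots,z_N)$, modulo the ideal of $V$. Fix a lift $\tilde P\in K^{N'+1}$ of $P$. Let $U_0$ be a smooth, dense, affine open subset of $X$ over which all of these data and identities extend, and on which the coordinates of $\tilde P$ generate the unit ideal. Assume from now on that $U\subseteq U_0$.

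Writing $\nu$ of a vector for the minimum over its coordinates, we set
\[\bD(\nu)=-\lim_{n\to\infty}\frac{\nu(F^n(\tilde P))}{qd^n},\qquad G_v(t)=\lim_{n\to\infty}\frac{\log\|F_t^n(\tilde P_t)\|_v}{qd^n}.\]
The height associated to the $G_v$ is $\h_{f_t}(P_t)$. Let $A_n\in k[U]^{N+1}$ consist of the first $N+1$ coordinates of $F^n(\tilde P)$. These have no common zero on $U$, and we put
\[\bD_n(\nu)=-\frac{\nu(A_n)}{qd^n},\qquad G_{n,v}=\frac{\log\|A_n\|_v}{qd^n}.\]
The next estimate, essentially that of \cite[Theorem~3.1]{cs}, is all that we need from the dynamics.

\begin{lemma}\label{lem:approx}
The limits above exist. There are an integer $C\geq1$ and an $M_k$-constant $c_v\geq 0$, with $c_v\in\log|k^*|_v$ for finite $v$, such that the functions
\[\rho_v=\log\|(1,x_1,\dots,x_r)\|_v+c_v\]
satisfy $|G_v|\leq C\rho_v$ and $|G_{n,v}-G_v|\leq Cd^{-n}\rho_v$ for all $n\geq 0$. Likewise $|\bD|\leq CH$ and $|\bD_n-\bD|\leq Cd^{-n}H$.
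\end{lemma}

\begin{proof}
Apply \eqref{eq:growth} to the coefficients of $F$, of $\tilde P$, and of the identities used to define $U_0$. For any non-zero $z$ in the cone over $V_t$, we find that each of
\[\log\|F_t(z)\|_v-d\log\|z\|_v,\qquad\log\|z\|_v-\log\|(z_0,\dots,z_N)\|_v,\qquad\log\|\tilde P_t\|_v\]
is at most $a\lambda_v(t)+O_v(1)$ in absolute value, for a fixed $a$. The claims about $G_v$ follow by summing a telescoping series. The same argument applies to each $\nu$, with the bound $aH(\nu)$.
\end{proof}

Finally, let $Y_n$ be the normalization of the closure in $X\times\PP^N$ of the graph of $[A_n]:U\to\PP^N$. It contains $U$, and $(\pi,[A_n])$ extends to a finite morphism
\[(\phi_1,\phi_2):Y_n\to\PP^r\times\PP^N.\]
The b-divisor $qd^n\bD_n$ is a Cartier divisor on $Y_n$, with line bundle $\phi_2^*\Ocal(1)$.

\section{Analytic properties}\label{sec:analytic}

In this section we fix a place $v$ and omit it from the notation. Implied constants in $\ll$ and $\gg$ depend only on $r$, $N$, $d$, $q$, and $C$; in particular, they do not depend on $v$. We regard our functions as defined on the complex manifold $U(\CC)$ if $v$ is archimedean, and on the Berkovich space of $U$ over $\CC_v$ otherwise. The inequalities of Section~\ref{sec:heights} extend to the latter by continuity.

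At an archimedean place we normalize $dd^c$ so that the Fubini--Study form $dd^c\log\|z\|$ has degree one. At a finite place we use the measures of Chambert-Loir \cite{cl}. These are compatible with extension of scalars, and may be computed over a finite extension $k'$ of $k_v$ as follows. Suppose that $u_i=\frac1{j_i}\log\|\alpha_i\|$ for $1\leq i\leq r$, where each $\alpha_i$ is a tuple of functions in $k'[U]$. Take a normal scheme $\mathcal{Y}$, flat and projective over the integers of $k'$, with generic fibre birational to $U$, on which each $\alpha_i$ generates an invertible fractional ideal $\Ocal(j_i\Dcal_i)$. The $\QQ$-Cartier divisors $\Dcal_i$ are nef. Each component $Z$ of the special fibre, of multiplicity $b_Z$ say, determines a point $\xi_Z$ of the Berkovich space of $U$, and
\begin{equation}\label{eq:CL}
dd^cu_1\wedge\cdots\wedge dd^cu_r=\sum_Z b_Z(\Dcal_1\cdots\Dcal_r\cdot Z)\,\delta_{\xi_Z}.
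\end{equation}
This measure is positive, multilinear, and independent of $\mathcal Y$. Its mass is the intersection number of the $\Dcal_i$ on the generic fibre.

Let $\mathcal T$ be the set of functions $\psi=\frac1j\log|s|$ with $0\neq s\in\Lcal(j(\bD+H))$ and $|s|_{\sup}\leq 1$, so that $\Lambda_{\bD+H}=\sup_{\mathcal T}\psi$. We will compare these functions with
\[\Phi_n=G_n+(1+10Cd^{-n})\rho.\]
By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:Phi}
9Cd^{-n}\rho\leq\Phi_n-G-\rho\leq 11Cd^{-n}\rho,
\end{equation}
so the $\Phi_n$ decrease with $n$. Since $\bD\leq CH$, Lemma~\ref{lem:weil}(a) gives
\begin{equation}\label{eq:start}
\psi\leq(1+C)\rho\leq\Phi_0\qquad(\psi\in\mathcal T).
\end{equation}

Given $\psi$ and $n$, we may replace $s$ by a power and assume that $qd^n\mid j$. As $\bD\leq\bD_n+Cd^{-n}H$, the function $s$ is a global section of the Cartier divisor $j(\bD_n+(1+Cd^{-n})H)$ on $Y_n$. Its norm is bounded, which means that
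\begin{equation}\label{eq:decay}
\psi-\Phi_n\leq-9Cd^{-n}\rho+O_{\psi,n}(1).
\end{equation}
Put $a_1=1+10Cd^{-n}$ and $a_2=1/(qd^n)$. Then $s$ also defines a section $\sigma$ of $\phi_1^*\Ocal(ja_1)\otimes\phi_2^*\Ocal(ja_2)$, vanishing outside $U$. For the standard metrics,
\[w:=\psi-\Phi_n=\tfrac1j\log\|\sigma\|+\text{constant}.\]

We first show that $w$ is close to its maximum on a set of definite mass. At archimedean places this rests on the following form of the maximum principle. Random hyperplanes are taken with respect to the unitarily invariant probability measure.

\begin{lemma}\label{lem:hyper}
Let $v$ be archimedean, and let $Z\subseteq Y_n(\CC)$ be an irreducible closed subvariety of positive dimension on which $\sigma\not\equiv0$. For $\delta>0$, let $S=\{z\in Z:w(z)>\max_Zw-\delta\}$, and let $p_i$ be the probability that a random hyperplane meets $\phi_i(S)$. Then
\[p_i\gg\min\{1,(\delta/a_i)^2\}\]
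for at least one $i\in\{1,2\}$. If $\dim Z>N$, this holds for $i=1$.
\end{lemma}

\begin{proof}
Suppose that $p_i<c\min\{1,(\delta/a_i)^2\}$ for both $i$, where $c\leq\frac12$ is small. For a random unit linear form $\beta$ on the target of $\phi_i$, the mean $\gamma_i$ and the variance of $\log(|\beta(z)|/\|z\|)$ are finite and independent of $z$. Let $\mathcal G_i$ be the set of $\beta$ with no zero on $\phi_i(S)$, and define the continuous function
\[\chi_i(z)=\frac1{1-p_i}\int_{\mathcal G_i}\left(\log\frac{|\beta(z)|}{\|z\|}-\gamma_i\right)d\beta.\]
The integral over all $\beta$ is zero. Applying Cauchy--Schwarz on the complement of $\mathcal G_i$ therefore gives $|\chi_i|\ll\sqrt{p_i}$. We choose $c$ so that this implies $a_i|\chi_i|\leq\delta/5$.

The function $w'=w-a_1\chi_1\circ\phi_1-a_2\chi_2\circ\phi_2$ is upper semicontinuous on $Z$. It is within $2\delta/5$ of $w$, so it attains its maximum only in $S$. It is also pluriharmonic on $S$: the section $\sigma$ has no zero there, and each term $\log\|z\|$ in the metric has been replaced by an average of terms $\log|\beta(z)|$ with $\beta$ non-vanishing. By the maximum principle on a resolution of $Z$, the set where $w'$ is maximal is open as well as closed. Hence $S=Z$. But some $\phi_i$ is non-constant on $Z$, and then $p_i=1$, a contradiction.

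If $\dim Z>N$, the fibre of $\phi_2|_Z$ through a maximum point of $w$ has a component of positive dimension through that point. Apply the first claim to this component, for which $p_2=0$.
\end{proof}

In the next two lemmas, $W$ denotes either $U$ or, when $v$ is archimedean and $N=1$, any smooth, irreducible, closed algebraic curve in $U(\CC)$. Let $e=\dim W$, so that $\min\{e,N\}=m$. Define the finite measure
\[\mu_n^W=\left(dd^c(G_n+\rho)|_W\right)^e,\qquad\text{and let}\qquad\epsilon_n=\begin{cases}0&\text{if }v\nmid\infty,\\ d^{-n/2}&\text{if }v\mid\infty\text{ and }e=1,\\ 1&\text{if }v\mid\infty\text{ and }e\geq2.\end{cases}\]

\begin{lemma}\label{lem:mass}
If $\psi\in\mathcal T$ is not identically $-\infty$ on $W$, and $w=\psi-\Phi_n$, then
\[\mu_n^W\left\{w\geq\sup\nolimits_Ww-\epsilon_n\right\}\gg d^{-mn}.\]
\end{lemma}

\begin{proof}
First let $v$ be finite, and let $s$ be defined over $k'$. Let $\mathcal Y$ be the normalization in $Y_n$ of $\PP^r\times\PP^N$ over the integers of $k'$. The maximum of $\|\sigma\|$ is attained at some $\xi_Z$. Indeed, after taking a power and rescaling, we may suppose that $\max_Z\|\sigma(\xi_Z)\|=1$. Then $\sigma$ is regular on $\mathcal Y$ by normality, so $\|\sigma\|\leq1$ everywhere. For this $Z$, the numbers
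\[\phi_1^*\Ocal(1)^{r-i}\cdot\phi_2^*\Ocal(1)^i\cdot Z\qquad(0\leq i\leq r)\]
are non-negative integers, and vanish for $i>N$. They do not all vanish, because $(\phi_1,\phi_2)$ is finite on $\mathcal Y$. By \eqref{eq:CL}, the point $\xi_Z$ has mass at least $a_2^m$.

Now let $v$ be archimedean. Write $dd^c(G_n+\rho)=\Omega=b_1\omega_1+b_2\omega_2$, where $\omega_i$ is the pull-back of the Fubini--Study form by $\phi_i$, and $b_1=1$, $b_2=a_2$. Put $\delta=\epsilon_n/e$. For an irreducible closed $Z\subseteq Y_n(\CC)$ with $\sigma|_Z\not\equiv 0$, let $I(Z)$ be the integral of $\Omega^{\dim Z}$ over
\[\{z\in Z:w(z)\geq\max\nolimits_Zw-\delta\dim Z\}.\]
For a point, $I(Z)=1$. If $1\leq\dim Z\leq e$, take $S$ and $i$ from Lemma~\ref{lem:hyper}. For almost every hyperplane meeting $\phi_i(S)$, the preimage in $Z$ is a divisor with a component $Z'$ meeting $S$. The domain of integration for $Z'$ is contained in that for $Z$. By Crofton's formula, $\omega_i$ is the average of the currents of integration over preimages of hyperplanes. Since $\Omega\geq b_i\omega_i$, we obtain
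\[I(Z)\geq b_ip_i\inf_{Z'}I(Z').\]
Our choice of $\delta$ gives $b_ip_i\gg d^{-n}$ in every case. If $\dim Z>N$, then $e\geq 2$ and we may take $i=1$, so that $b_ip_i\gg1$. Starting from the closure of $W$, we therefore lose a factor $d^{-n}$ at no more than $m$ of the $e$ steps.
\end{proof}

Now set
\[\eta_n^W=\max\Big\{0,\ \sup_{\psi\in\mathcal T}\sup_W(\psi-\Phi_n)\Big\}.\]
This sequence is non-decreasing, and $\eta_0^W=0$ by \eqref{eq:start}. The following lemma is the main step.

\begin{lemma}\label{lem:increments}
The numbers $\eta_n^W$ are finite, and for every $\ell\geq1$,
\[\sum_{n=1}^\ell d^{-(m-1)n}\max\{0,\eta_n^W-\eta_{n-1}^W-\epsilon_n\}\ll\int\rho\,d\mu_\ell^W.\]
\end{lemma}

\begin{proof}
We work on $W$ and drop the superscripts. Let $1\leq n\leq\ell$, and suppose that $\eta_{n-1}<\eta<\eta_n-\epsilon_n$, with $\eta$ in the dense set $\log|\kb^*|$. We claim that
\begin{equation}\label{eq:tail}
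\mu_\ell\left\{\rho\geq\frac{d^{n-1}(\eta-\eta_{n-1})}{11C}\right\}\geq cd^{-mn},
\end{equation}
with $c\gg 1$. Choose $\psi\in\mathcal T$ such that $w=\psi-\Phi_n$ has supremum greater than $\eta+\epsilon_n$, and put
\[u=2G_\ell+(2+6Cd^{-n})\rho,\qquad u'=\psi-\eta+G_n+\rho.\]
Then $u'-u=w-\eta+2(G_n-G_\ell)+4Cd^{-n}\rho$. Since $|G_n-G_\ell|\leq2Cd^{-n}\rho$, we have
\begin{equation}\label{eq:sandwich}
w-\eta\leq u'-u\leq w-\eta+8Cd^{-n}\rho.
\end{equation}
In particular, \eqref{eq:decay} shows that $u'-u$ is bounded above, and tends to $-\infty$ as $\rho\to\infty$.

We now use the comparison principle, in the form
\begin{equation}\label{eq:comparison}
\mu_n\{u'>u\}\leq(dd^cu)^e\{u'\geq u\}.
\end{equation}
If $v$ is archimedean, the set $\{u'\geq u\}$ is compact and contains no zero of $s$. So $(dd^cu')^e=\mu_n$ near it, and \eqref{eq:comparison} is the comparison theorem of Bedford and Taylor \cite{bt}.

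If $v$ is finite we argue directly (compare \cite{bfj}). Write $u=\frac1J\log\|\alpha\|$ and $u'=\frac1J\log\|\alpha'\|$ for tuples $\alpha,\alpha'$. Let $\Dcal$, $\Dcal'$, and $\Dcal''$ be the nef divisors attached to $u$, $u'$, and $\max\{u,u'\}$ on a common $\mathcal Y$. Locally, $\Ocal(J\Dcal'')$ is generated by an entry of $\alpha$ or by an entry of $\alpha'$. Hence $\Dcal''-\Dcal$ and $\Dcal''-\Dcal'$ are effective with disjoint supports. If $u'>u$ at $\xi_Z$, then $Z$ lies in the first support and so misses the second, which gives $(\Dcal'')^r\cdot Z=(\Dcal')^r\cdot Z$. If $u'<u$ at $\xi_Z$, then similarly $(\Dcal'')^r\cdot Z=\Dcal^r\cdot Z$. The divisor $\Dcal'$ is $\QQ$-linearly equivalent to the one attached to $G_n+\rho$, so its measure is $\mu_n$. Therefore
\[\mu_n\{u'>u\}+(dd^cu)^r\{u'<u\}\]
is at most the total mass attached to $\Dcal''$. Since $u'-u$ is bounded above, $\Dcal''$ and $\Dcal$ agree on the generic fibre, so this is also the total mass of $(dd^cu)^r$. This proves \eqref{eq:comparison}.

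By \eqref{eq:sandwich} and Lemma~\ref{lem:mass}, the left side of \eqref{eq:comparison} is $\gg d^{-mn}$. By multilinearity, $(dd^cu)^e\leq(2+6C)^e\mu_\ell$. On the set $\{u'\geq u\}$, the inequalities \eqref{eq:sandwich} and \eqref{eq:Phi} give
\[\eta\leq w+8Cd^{-n}\rho\leq\eta_{n-1}+\Phi_{n-1}-\Phi_n+8Cd^{-n}\rho\leq\eta_{n-1}+11Cd^{1-n}\rho.\]
This proves \eqref{eq:tail}.

As $\mu_\ell$ is finite, \eqref{eq:tail} cannot hold for arbitrarily large $\eta$. So each $\eta_n$ is finite, by induction. Put
\[T_n=\frac{d^{n-1}}{11C}\max\{0,\eta_n-\eta_{n-1}-\epsilon_n\}.\]
Letting $\eta$ increase in \eqref{eq:tail}, we see that the decreasing rearrangement of $\rho\geq 0$ with respect to $\mu_\ell$ is at least $T_n$ on $(0,cd^{-mn})$. Integrating it over the disjoint intervals $(cd^{-m(n+1)},cd^{-mn})$ yields
\[\int\rho\,d\mu_\ell\geq\frac c2\sum_{n=1}^\ell d^{-mn}T_n.\qedhere\]
\end{proof}

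It remains to remove the $\epsilon_n$. Write $\eta_n=\eta_n^U$ and $\kappa_\ell=\int\rho\,d\mu_\ell^U$.

\begin{lemma}\label{lem:local}
For every $\ell\geq1$,
\[\sum_{n=1}^\ell d^{-(m-1)n}(\eta_n-\eta_{n-1})\ll\begin{cases}\kappa_\ell&\text{if }v\nmid\infty,\\ \kappa_\ell+1&\text{if }v\mid\infty.\end{cases}\]
\end{lemma}

\begin{proof}
This follows from Lemma~\ref{lem:increments} with $W=U$ whenever $\sum d^{-(m-1)n}\epsilon_n$ converges. The only case left is that in which $v$ is archimedean and $N=1<r$. There we must show that $\eta_\ell\ll\kappa_\ell+1$.

Fix $\psi\in\mathcal T$, and let $w=\psi-\Phi_\ell$. Let $\Gamma\subseteq U(\CC)$ be the preimage under $\pi$ of the intersection of $r-1$ independent random hyperplanes. By Bertini's theorem it is almost surely a smooth curve. Apply the last claim of Lemma~\ref{lem:hyper} with $\delta=1/r$ a total of $r-1$ times, starting with $Z=Y_\ell$ and passing each time to a component which meets $S$. We find that, with probability at least some $p\gg1$, the curve $\Gamma$ contains a point at which $w>\sup_Uw-1$. On the other hand, by Crofton's formula, the mean of $\int_\Gamma\rho\,dd^c(G_\ell+\rho)$ is
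\[\int_U\rho\,dd^c(G_\ell+\rho)\wedge(dd^c\rho)^{r-1}\leq\kappa_\ell.\]
By Markov's inequality, some smooth $\Gamma$ has a component $W$ with $\sup_Ww>\sup_Uw-1$ and $\int\rho\,d\mu_\ell^W\leq2\kappa_\ell/p$. Lemma~\ref{lem:increments} for this curve gives
\[\sup\nolimits_Uw\leq1+\eta_\ell^W\ll1+\sum_{n\geq1}d^{-n/2}+\kappa_\ell,\]
uniformly in $\psi$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

We restore $v$ to the notation, and bound the integrals $\kappa_{\ell,v}$ at all places at once.

\begin{lemma}\label{lem:global}
The sum $\sum_vn_v\kappa_{\ell,v}$ is bounded independently of $\ell$.
\end{lemma}

\begin{proof}
On $Y_\ell$, consider the adelic $\QQ$-divisors
\[\overline H=\big(H,(\rho_v)_v\big)\qquad\text{and}\qquad\overline M=\big(\bD_\ell+H,(G_{\ell,v}+\rho_v)_v\big).\]
Up to the constants $c_v\geq0$, their metrized line bundles are non-negative combinations of the pull-backs by $\phi_1$ and $\phi_2$ of $\Ocal(1)$ with its standard metrics. Arithmetic intersection numbers are symmetric, multilinear, and invariant under birational pull-back. They also satisfy the induction formula \cite{cl, clt}: if $\overline E=(E,(g_v)_v)$ with $E$ effective, and each $\overline M_i$ is $\overline H$ or $\overline M$, then
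\[\overline E\cdot\overline M_1\cdots\overline M_r=(\overline M_1\cdots\overline M_r\mid E)+\sum_vn_v\int g_v\,c_1(\overline M_1)_v\wedge\cdots\wedge c_1(\overline M_r)_v,\]
and likewise on subvarieties. The first term on the right is non-negative. This follows by induction on dimension from the same formula, because the coordinate sections of $\Ocal(1)$ have no common zero and have norm at most $1$ at every place.

Taking $\overline E=\overline H$ gives $\sum n_v\kappa_{\ell,v}\leq\overline H\cdot\overline M^r$. By Lemma~\ref{lem:approx}, $(2C+1)\overline H-\overline M$ has an effective divisor and non-negative Green functions. So its product with any $\overline M_1\cdots\overline M_r$ is non-negative. Replacing the factors $\overline M$ one at a time, we obtain
\[\sum_vn_v\kappa_{\ell,v}\leq(2C+1)^r\,\overline H^{r+1}.\]
The right side can be computed on $X$, and does not depend on $\ell$.
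\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first bound the error above. Let $d^n\geq C$, let $j=qd^n$, and put $x_0=1$. Since $\bD_n\leq\bD+Cd^{-n}H$, each function $s=A_{n,i}x_l^{j-qC}$ lies in $\Lcal(j(\bD+H))$. Where $\lambda_v=0$ we have $\frac1j\log|s|_v\leq G_{n,v}\leq2C\rho_v=O_v(1)$, uniformly in $n$. Hence
\[\Lambda_{\bD+H,v}\geq\tfrac1j\log\max_i|A_{n,i}|_v+(1-Cd^{-n})\lambda_v+O_v(1).\]
Letting $n\to\infty$ gives
\begin{equation}\label{eq:easy}
\lambda_{\bD,v}\geq G_v+O_v(1),
\end{equation}
and so $\h_{f_t}(P_t)\leq h_\bD(t)+O(1)$.

In the other direction, $\Lambda_{\bD+H,v}\leq\Phi_{n,v}+\eta_{n,v}$ by definition. With \eqref{eq:Phi} this gives
\[\lambda_{\bD,v}\leq G_v+11Cd^{-n}\lambda_v+\eta_{n,v}+O_v(1),\]
uniformly in $n$. Setting $\overline\eta_n=\sum_vn_v\eta_{n,v}$, we obtain
\begin{equation}\label{eq:hard}
h_\bD(t)-\h_{f_t}(P_t)\leq11Cd^{-n}h(t)+\overline\eta_n+O(1)
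\end{equation}
for all $n\geq 0$ and $t\in U(\kb)$. Now sum Lemma~\ref{lem:local} over $v$, apply Lemma~\ref{lem:global}, and let $\ell\to\infty$. This shows that each $\overline\eta_n$ is finite and that
\[\sum_{n=1}^\infty d^{-(m-1)n}(\overline\eta_n-\overline\eta_{n-1})<\infty.\]

If $m=1$, the $\overline\eta_n$ are therefore bounded, and we let $n\to\infty$ in \eqref{eq:hard}. If $m\geq2$, Kronecker's lemma gives $\overline\eta_n=o(d^{(m-1)n})$. Fix $B\geq1$, and take the least $n\geq0$ with $d^n\geq Bh(t)^{1/m}$. The right side of \eqref{eq:hard} is then at most
\[11CB^{-1}h(t)^{1-1/m}+o\big(h(t)^{1-1/m}\big).\]
Since $B$ is arbitrary, the theorem follows.
\end{proof}

\begin{remark}
When $m=1$, the proof shows that $|G_v-\lambda_{\bD,v}|\leq b_v$ on $U(\CC_v)$, for constants with $\sum n_vb_v<\infty$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) We may extend $k$ and replace $X$ by the model carrying $E$. This does not change $\bD$, and any two choices of $h$ are comparable on a dense open set. Choose $\pi$ with $U\subseteq U_0\setminus\Supp(E)$. After composing $\pi$ with a power map of $\PP^r$, the divisor $E+H$ is ample. By Lemma~\ref{lem:weil}(b), the functions $\Lambda_{E+H,v}-\lambda_v$ give a Weil height for $E$. Both claims now follow from Theorem~\ref{th:main} and the monotonicity of $\Lambda$.

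(b) If $\bD$ is Cartier, apply (a) with $E=\bD$. Conversely, suppose that $\h_{f_t}(P_t)=h_E(t)+o(h(t))$ on a dense open set $U'\subseteq U$. We may assume that $r\geq2$ and that $E$ lies on a smooth model $X_1$. Let $p:X_2\to X_1$ be any smooth model above $X_1$. Write $\bD_{X_2}$ and $\bD_{n,X_2}$ for the divisors on $X_2$ whose coefficients are given by $\bD$ and $\bD_n$.

Fix very ample divisors $B_1,\dots,B_{r-1}$ on $X_2$. For each $n$, a general complete intersection $\Gamma$ of these is a smooth curve which meets $U'$ and avoids the indeterminacy locus of $[A_n]$. By Lemma~\ref{lem:approx},
\[\left|h_E(t)-\frac{h([A_n(t)])}{qd^n}\right|\leq Cd^{-n}h(t)+o(h(t))\]
on $U'$. Heights on a curve are asymptotically proportional to the degrees of their divisors \cite[Chapter~4]{lang}, so
\[|(p^*E-\bD_{n,X_2})\cdot\Gamma|\leq Cd^{-n}H\cdot\Gamma.\]
Letting $n\to\infty$ gives $(p^*E-\bD_{X_2})\cdot B_1\cdots B_{r-1}=0$. By linearity this holds for all divisors $B_i$, and so $p^*E-\bD_{X_2}$ is numerically trivial by the Hodge index theorem. The same is true on $X_1$. Thus $\bD_{X_2}-p^*\bD_{X_1}$ is numerically trivial and $p$-exceptional, and it vanishes by the negativity lemma \cite[Lemma~3.39]{km}. As $X_2$ was arbitrary, $\bD$ is Cartier.
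\end{proof}

\section{Proof of Theorem~\ref{th:sharp}}

We construct a family in which the coordinates of $F^n(\tilde P)$ never have a common zero, but come extremely close to having one $2$-adically.

Suppose first that $r=N=m\geq2$. Let $t_1,\dots,t_m$ be affine coordinates on $X=\PP^m$, let $h$ be the usual height, and put $e=d-1\geq 2$. Define
\begin{align*}
F_0&=z_0^e(z_1-t_1z_0),\\
F_1&=z_1^e(z_1-t_1z_0)+t_mz_0^d,\\
F_i&=z_i^e(z_i-t_iz_0)\qquad(2\leq i\leq m-1),\\
F_m&=z_m^d,
\end{align*}
and let
\[\tilde P=(1,\ 2+t_m^2,\ t_1^2,\ \dots,\ t_{m-1}^2),\qquad A_n=F^n(\tilde P).\]
If $t_m\neq0$, then $F_0=F_1=0$ forces $z_0=0$, so the $F_i$ vanish together only at the origin. Thus $F$ defines an endomorphism $f_t$ of $\PP^m$ of degree $d$.

\begin{lemma}\label{lem:nobase}
Each $[A_n]$ is a morphism $\PP^m\to\PP^m$ of degree $2d^n$, and $\bD$ is twice the hyperplane at infinity. Moreover, $G_\infty(t)\leq2\log\max\{1,|t_1|,\dots,|t_m|\}+2\log3$.
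\end{lemma}

\begin{proof}
By induction, $\deg A_{n,0}\leq2d^n-2$, while $A_{n,1},A_{n,2},\dots,A_{n,m}$ have leading forms $t_m^{2d^n},t_1^{2d^n},\dots,t_{m-1}^{2d^n}$. So there is no base point at infinity. At an affine common zero we must have $t_m=0$, and $A_{n,m}=t_{m-1}^{2d^n}$ forces $t_{m-1}=0$. If $t_i=0$ with $2\leq i\leq m-1$, then $F_i=z_i^d$, so $A_{n,i}=t_{i-1}^{2d^n}$ and $t_{i-1}=0$. Thus $t=0$. But then $A_{n,1}=2^{d^n}\neq0$. Hence each $\bD_n$ is twice the hyperplane at infinity, and so is $\bD$.

For the last claim, put $T=\max\{1,|t_1|,\dots,|t_m|\}$ and $R(z)=\max\{T|z_0|,|z_1|,\dots,|z_m|\}$. Then $R(F(z))\leq3R(z)^d$ and $R(\tilde P)\leq3T^2$, and the claim follows by iteration.
\end{proof}

\begin{lemma}\label{lem:2adic}
Let $n\geq1$ and $Q=e^nd^{(m-1)n}$. There is a $t^*\in\ZZ_2^m$, with $t_m^*=0$, such that $A_{n+1}(t^*)\equiv0\pmod{2^Q}$.
\end{lemma}

\begin{proof}
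Set $t_m=0$ and $t_1=2^{e^n}$. These values determine $A_{j,0}$ and $A_{j,1}$. For $0\leq j\leq n$ we have, by induction,
\[A_{j,1}=2^{e^j}A_{j,0},\qquad\ord_2(A_{j,0})=d^j-e^j,\qquad A_{j+1,0}=A_{j,0}^d(2^{e^j}-t_1).\]
In particular $A_{n,1}=t_1A_{n,0}$, and so $A_{n+1,0}=A_{n+1,1}=0$.

We now choose $t_2,\dots,t_{m-1}$ in turn, so that
\[\ord_2(t_i)\geq e^nd^{(i-1)n}\qquad\text{and}\qquad A_{n+1,i}=0.\]
Note that $A_{j,i}$ depends only on $t_1$, $t_m$, $t_{i-1}$, and $t_i$. Suppose that $t_{i-1}$ has been chosen with $\ord_2(t_{i-1})\geq a=e^nd^{(i-2)n}$, and write $t_i=2^{ad^n}y$. Since $d^n\geq2d^j$ for $j<n$, induction on $j$ gives $A_{j,i}\in2^{2ad^j}\ZZ_2[y]$ for $0\leq j\leq n$. The equation $A_{n,i}=t_iA_{n,0}$ reads
\[y=\frac{A_{n,i}}{2^{ad^n}A_{n,0}}.\]
Its right side lies in $2\ZZ_2[y]$, because $ad^n-(d^n-e^n)\geq1$. It is therefore a contraction of $\ZZ_2$, and has a fixed point. For this $y$ we have $A_{n+1,i}=0$.

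Finally, $A_{n+1,m}=t_{m-1}^{2d^{n+1}}$ has valuation at least $2d^{n+1}e^nd^{(m-2)n}\geq Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
With $n$, $Q$, and $t^*$ as in Lemma~\ref{lem:2adic}, let
\[\Sigma_n=\left\{t\in\ZZ^m:t\equiv t^*\ (\mathrm{mod}\ 2^Q)\text{ and }1\leq t_i\leq2^{2Q}\text{ for all }i\right\}.\]
This is a product of $m$ sets of size $2^Q$, so the union of any infinitely many $\Sigma_n$ is Zariski dense. For $t\in\Sigma_n$, the coordinate $t_m$ is a non-zero multiple of $2^Q$. Hence $f_t$ is a morphism and $Q\log2\leq h(t)\leq2Q\log2$.

At such a point, $F_t$ and $\tilde P_t$ have integer coefficients, so $G_p(t)\leq0$ for every prime $p$. Since $2^Q$ divides $A_{n+1}(t)$, homogeneity gives the stronger bound $G_2(t)\leq-Qd^{-n-1}\log2$. Adding the archimedean estimate of Lemma~\ref{lem:nobase}, and noting that $Qd^{-n}=Q^\theta$, we obtain
\[\h_{f_t}(P_t)\leq2h(t)+2\log3-\frac{\log2}{d}\,Q^\theta.\]
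Taking $n$ large proves the theorem when $r=N=m$.

If $N>m$, adjoin the forms $F_i=z_i^d$ for $m<i\leq N$, and let the new coordinates of $\tilde P$ be zero. This changes neither $\bD$ nor $\h_{f_t}(P_t)$. If $r>m$, pull the family back to $\PP^m\times\PP^{r-m}$, and replace $\Sigma_n$ by $\Sigma_n\times\{1,\dots,2^Q\}^{r-m}$. The union of these sets is again Zariski dense, and any ample height on them is $O(Q)$, so the same estimate applies.
\end{proof}

\end{document}
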